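\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}

\title{Curvature bounds of spaces glued by reflections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that copies of a CAT($\kappa$) space, glued along convex mirrors according to a Coxeter group, form a CAT($\kappa$) space precisely when the mirrors pairwise enclose large enough angles. This decides, in all dimensions, which branched covers of reflection type satisfy an upper curvature bound.
\end{abstract}

\maketitle

\section{Introduction}

We study spaces which a reflection group assembles from copies of a single piece. Let $(W,S)$ be a Coxeter system with $S$ finite, and let $m_{st}$ be the order of $st$. Let $Z$ be a metric space with closed subsets $Z_s$, $s\in S$, called \emph{mirrors}. The \emph{development} $\U(W,Z)$ consists of one copy $wZ$ of $Z$ for each $w\in W$, with $wZ$ glued to $wsZ$ along $Z_s$.

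For convex sets $A,B$ and $p\in A\cap B$, let $\angle_p(A,B)$ be the infimum of $\frac\pi2$ and of all angles $\angle_p(x,y)$ of the following kind: $x\in A$ and $y\in B$ are close to $p$ but different from it, and $p$ is the point of $A\cap B$ nearest to $x$. We prove

\begin{thm}\label{thm_main}
Let $\kappa\leq0$ and let $Z$ be a CAT($\kappa$) space with non-empty closed convex mirrors. Then $\U(W,Z)$ is CAT($\kappa$) if and only if, for all $s\neq t$ with $m_{st}<\infty$, the mirrors $Z_s$ and $Z_t$ intersect and
\begin{equation}\label{eq_angle}
\angle_p(Z_s,Z_t)\geq\frac{\pi}{m_{st}}\qquad\text{for all }p\in Z_s\cap Z_t.
\end{equation}
\end{thm}

The problem of deciding when such a space has an upper curvature bound goes back to Gromov \cite[Section~4]{Gro87} and to Charney and Davis \cite{CD93}, who studied it for branched covers of Riemannian manifolds. The criterion of Charney and Davis asks that the links of the \emph{cover} be CAT(1). See also Allcock \cite{All}, who points out a gap in their argument, proves a related criterion and stresses that it is hard to verify. The difficulty is to exclude short closed geodesics in piecewise spherical complexes of arbitrary dimension.

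To our knowledge, for developments this had been done only in special situations. One mirror is handled by Reshetnyak's gluing theorem, and right-angled groups by repeated doubling. Low-dimensional cases are treated in \cite{Sta,CD93}. Moussong's theorem \cite{Mou,Dav} covers a particular piecewise euclidean $Z$ for each $W$. Certain spherical simplices are covered by the theory of polar duals of hyperbolic polyhedra \cite{HR,CD95}.

Theorem~\ref{thm_main} requires neither a polyhedral structure, nor local compactness, nor finite stabilizers. For geodesic $Z$ its assumptions cannot be weakened, since $Z$ embeds isometrically in the development and $Z_s=Z\cap sZ$. For positive bounds one more condition appears. Here convexity refers to geodesics shorter than $\pi$, and mirrors may be empty.

\begin{thm}\label{thm_one}
Let $Z$ be a CAT(1) space with closed convex mirrors. Then $\U(W,Z)$ is CAT(1) if and only if, for all $s\neq t$ with $m_{st}<\infty$, condition \eqref{eq_angle} holds and
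\begin{equation}\label{eq_far}
|x,Z_t|\geq\frac{\pi}{m_{st}}\qquad\text{for all }x\in Z_s\text{ with }|x,Z_s\cap Z_t|\geq\frac\pi2 .
\end{equation}
\end{thm}

The two theorems have a common local form. We set $\frac\pi\infty=0$.

\begin{cor}\label{cor_local}
Let $Z$ be a complete length space of curvature at most $\kappa\in\R$, with closed and locally convex mirrors. Then $\U(W,Z)$ has curvature at most $\kappa$ if and only if \eqref{eq_angle} holds for all $s\neq t$.
\end{cor}

If $Z$ is Riemannian, \eqref{eq_angle} is a condition on convex cones in the euclidean tangent spaces of the \emph{base}. Thus Corollary~\ref{cor_local} solves the problem above for covers of reflection type. It also turns out that only the dihedral subgroups matter:

\begin{cor}\label{cor_pairs}
In the setting of Theorem~\ref{thm_main} or Theorem~\ref{thm_one}, the space $\U(W,Z)$ is CAT($\kappa$) if and only if $\U(\langle s,t\rangle,Z)$ is CAT($\kappa$) for all $s\neq t$. In this case $\U(W',Z)$ is CAT($\kappa$) for every Coxeter system $(W',S)$ with $m'_{st}\geq m_{st}$ for all $s,t$.
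\end{cor}

For polyhedra we obtain a version of Poincar\'e's theorem on reflection groups in which the equalities are replaced by inequalities.

\begin{cor}\label{cor_poly}
Let $P$ be a convex polyhedron with non-empty interior in a simply connected space form of curvature $\kappa$ and dimension at least two, and take its facets as mirrors. Assume that the hyperplanes of any two facets either bound a wedge of angle $\theta_{st}\leq\frac\pi2$ containing $P$, or are disjoint, in which case we set $\theta_{st}=0$. Then $\U(W,P)$ is CAT($\kappa$) if and only if $\theta_{st}\geq\frac{\pi}{m_{st}}$ for all $s\neq t$.
\end{cor}

In particular, the Coxeter complex of $W$ is CAT(1) when it is built from any spherical simplex with dihedral angles in $[\frac\pi{m_{st}},\frac\pi2]$. Obtuse angles must be excluded here. The spherical triangle with angles $\frac\pi2,\frac{2\pi}3,\frac{2\pi}3$ has two sides longer than $\frac\pi2$ and a third side of length $\arccos\frac13$. It violates \eqref{eq_far} for $W=(\mathbb Z/2)^3$.

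Theorem~\ref{thm_one} also applies to branched covers of round spheres. Let $W$ be finite of rank $n\geq3$. Let $Z\subset\mathbb S^{n-1}$ be a hemisphere, and triangulate its equator as the boundary of a simplex, with vertices $v_s$ and opposite convex facets $Z_s$. The quotient of $\U(W,Z)$ by the rotation subgroup of $W$ is the round sphere, and the branching order along $Z_s\cap Z_t$ is $m_{st}$. So \eqref{eq_angle} and \eqref{eq_far} decide whether this cover is CAT(1). For $n=3$ they reduce to $|v_s,v_t|\geq\frac\pi{m_{st}}$; compare \cite{CD93}. Covers with other local groups, such as complex reflection groups, are not treated here.

Finally, the CAT($\kappa$) inequality passes from $\U(W,Z)$ to the corresponding realization of any building of type $(W,S)$, see \cite[Section~12.2]{AB}.

\bigskip

\noindent{\bf Sketch of proof.}
We cut the development along its walls, and the task is to show that they are convex. Every root defines a function whose restriction to each copy of $Z$ is a linear combination of the distances to the mirrors. We prove that its positive part is convex along geodesics. By the triangle inequality alone, this follows from an upper bound for distances in the development. To obtain that bound we need a short path in $Z$ which visits a sequence of mirrors. We read off from a straight segment in the Tits cone when, and with what force, the path should be pulled towards each mirror. The angle condition yields a maximum principle, which shows that the pulled path does reach the mirrors.

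\section{Metric geometry}

\subsection{Basics and notation}
Distances are written as $|x,y|$, and $d_A=|\cdot,A|$ is the distance to a subset $A$. All CAT($\kappa$) spaces are complete. Derivatives along geodesics are one-sided.

Let $Z$ be CAT(0). We use the following facts from \cite[Chapters~II.1--II.3]{BH}, \cite[Section~2]{Stu} and \cite[Chapter~2]{Bac}. If $z_\sigma$ divides the segment from $z$ to $z'$ in the ratio $\sigma:1-\sigma$, then
\begin{equation}\label{eq_cat}
|y,z_\sigma|^2\leq(1-\sigma)|y,z|^2+\sigma|y,z'|^2-\sigma(1-\sigma)|z,z'|^2 .
\end{equation}
Any four points satisfy
\begin{equation}\label{eq_quad}
|z,y'|^2+|z',y|^2\leq|z,y|^2+|z',y'|^2+2\,|z,z'|\cdot|y,y'| .
\end{equation}
Triangles have angle sum at most $\pi$, quadrangles have angle sum at most $2\pi$, and the first variation formula holds.

Let $A\subset Z$ be non-empty, closed and convex. Then $d_A$ is convex, and each $z$ has a unique nearest point $z'\in A$, its \emph{projection}. For $y\in A$ we have $|z,y|^2\geq|z,z'|^2+|z',y|^2$, and $\angle_{z'}(z,y)\geq\frac\pi2$ whenever this angle is defined. A continuous convex function on $Z$ with bounded sublevel sets attains its minimum.

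We need two theorems of Reshetnyak \cite{AKP}. Two CAT($\kappa$) spaces glued along a closed convex subset form a CAT($\kappa$) space. Every closed polygon in a CAT(0) space is \emph{majorized} by a convex plane figure, possibly degenerate: there is a $1$-Lipschitz map from the figure which sends its boundary to the polygon and preserves arc length there.

\subsection{Angles between convex sets}
Let $A,B$ be closed convex subsets of a CAT(0) space, and let $0<\theta\leq\frac\pi2$. We write $\angle(A,B)\geq\theta$ if $A\cap B\neq\emptyset$ and $\angle_p(A,B)\geq\theta$ for all $p\in A\cap B$. For linear subspaces this is a bound on the Friedrichs angle. Such bounds, for pairs of subspaces, underlie the fixed point theorems of \cite{DJ,Kas}.

\begin{lem}\label{lem_sine}
If $A\cap B\neq\emptyset$ and $d_B\geq\sin\theta\cdot d_{A\cap B}$ on $A$, then $\angle(A,B)\geq\theta$.
\end{lem}

\begin{proof}
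Let $p,x,y$ be as in the definition of $\angle_p(A,B)$, with $\varphi=\angle_p(x,y)<\frac\pi2$. Let $x_r\in px$ and $y_r\in py$ have distances $r$ and $r\cos\varphi$ from $p$. The projection of $x_r$ to $A\cap B$ is $p$. Hence $r\sin\theta\leq|x_r,y_r|=r\sin\varphi+o(r)$, and $\varphi\geq\theta$.
\end{proof}

The next lemma describes how distances change when a point moves towards a convex set.

\begin{lem}\label{lem_move}
Let $B\neq\emptyset$ and $z\notin B$. Let $\gamma$ be the unit speed geodesic from $z$ to its projection $z'\in B$.
\begin{enumerate}
\item For every $y$, the derivative of $\frac12|y,\gamma(r)|^2$ at $0$ is at most $d_B(y)-d_B(z)$.
\item If $\angle(A,B)\geq\theta$, then $(d_A\circ\gamma)'(0)\leq\cos\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Set $d=|z,z'|$. By \eqref{eq_cat}, the derivative is at most
\[\frac{|y,z'|^2-|y,z|^2-d^2}{2d}.\]
Let $y'$ be the projection of $y$ to $B$. Inserting $|z,y'|^2\geq d^2+|z',y'|^2$ in \eqref{eq_quad} gives $|y,z'|^2-|y,z|^2\leq2d\cdot d_B(y)-d^2$, as required.

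(2) Suppose first that $z\notin A$, and let $x$ be its projection to $A$. As $d_A\leq|x,\cdot|$ with equality at $z$, it suffices to prove $\angle_z(x,z')\leq\pi-\theta$. This is clear if $x=z'$. If $x\neq z'$, and $x\in B$ or $z'\in A$, then the triangle $zxz'$ has an angle of at least $\frac\pi2$ at $z'$ or at $x$. Its angle at $z$ is then at most $\frac\pi2$. In the remaining case let $p$ be the projection of $x$ to $A\cap B$. The quadrangle $zxpz'$ has distinct vertices. Its angles at $x$ and $z'$ are at least $\frac\pi2$, and its angle at $p$ is at least $\theta$. This leaves at most $\pi-\theta$ for the angle at $z$.

Suppose now that $z\in A$, and let $p$ be its projection to $A\cap B$. If $p=z'$, then $\gamma$ lies in $A$. Otherwise the triangle $zpz'$ has angles at least $\theta$ at $p$ and at least $\frac\pi2$ at $z'$. Thus $\gamma$ makes an angle of at most $\frac\pi2-\theta$ with the segment $zp\subset A$, and $d_A(\gamma(r))\leq r\cos\theta+o(r)$.
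\end{proof}

\section{Developments}

\subsection{Coxeter groups}
Set $a_{st}=-\cos\frac\pi{m_{st}}$, so that $a_{ss}=1$. Let $V$ be the real vector space with basis $(\alpha_s)_{s\in S}$ and symmetric bilinear form $(\alpha_s,\alpha_t)=a_{st}$. The group $W$ acts on $V$ by $sv=v-2(v,\alpha_s)\alpha_s$ and preserves the form. The vectors $w\alpha_s$ are the \emph{roots}. We write $\ell$ for word length and $W_J$ for the subgroup generated by $J\subset S$. Elements of $W_J$ do not change the coefficients of a vector outside $J$. The following can be found in \cite[Chapter~5]{Hum}.

\begin{itemize}
\item[(W1)] Every root is \emph{positive} or \emph{negative}: its coefficients are all $\geq0$ or all $\leq0$. We have $\ell(ws)<\ell(w)$ if and only if $w\alpha_s$ is negative. Exactly $\ell(w)$ positive roots are made negative by $w$. For each root $\beta$, the reflection $v\mapsto v-2(v,\beta)\beta$ belongs to $W$.
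\item[(W2)] Any word can be turned into a reduced word for the same element by deleting letters. Reduced words for elements of $W_J$ have all their letters in $J$.
\item[(W3)] Let $Q\subset V^*$ consist of the functionals which are $\geq0$ on all $\alpha_s$. The \emph{Tits cone} $\bigcup_wwQ$ is a convex cone. If $\eta$ and $w\eta$ lie in $Q$, then $w\in W_J$ for $J=\{s:\eta(\alpha_s)=0\}$.
\end{itemize}

\subsection{The glued metric}
Let $Z$ be a complete metric space with closed mirrors, and put $S(z)=\{s:z\in Z_s\}$. As a set, $\U=\U(W,Z)$ is the quotient of $W\times Z$ in which $(w,z)$ and $(w',z)$ are identified if $w^{-1}w'\in W_{S(z)}$, see \cite[Chapter~5]{Dav}. We write $wz$ for the class of $(w,z)$, identify $Z$ with $1Z$, and call the sets $wZ$ \emph{chambers}.

A \emph{chain} from $wx$ to $w'y$ is a word $s_1\cdots s_k=w^{-1}w'$ together with points
\[z_0=x,\qquad z_i\in Z_{s_i}\ \ (1\leq i\leq k),\qquad z_{k+1}=y.\]
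Its length is $\sum|z_i,z_{i+1}|$. The distance $|wx,w'y|\in[0,\infty]$ is the infimum of these lengths. It is $W$-invariant, and each chamber is isometric to $Z$.

Let $z\in Z$ and $J=S(z)$. Every chamber $uZ$ with $u\in W_J$ contains $z$, so
\begin{equation}\label{eq_star}
|z,uy|=|z,y|\qquad\text{for }u\in W_J,\ y\in Z.
\end{equation}
Short chains starting at $z$ only use letters from $J$. Hence $W_JZ$ contains a ball around $z$. It follows that distinct points have positive distance, and that distances between distinct points of the orbit $Wz$ are bounded away from zero. The space $\U$ is complete: if $w_nz_n$ is a Cauchy sequence, then $z_n$ converges to some $z$, and $w_nz$ is eventually constant.

From here until the end of Section~\ref{sec_proof}, $Z$ is CAT(0) and its mirrors are non-empty, closed and convex. We call a geodesic in $\U$ \emph{polygonal} if it consists of finitely many segments, each lying in a chamber.

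\begin{lem}\label{lem_geo}
For $J\subset S$, any two points of $W_JZ$ are joined by a polygonal geodesic of $\U$ which lies in $W_JZ$.
\end{lem}

\begin{proof}
Deleting points from a chain does not increase its length. By (W2), we may therefore restrict to the finitely many reduced words for a given element of $W_J$. For each of them, length is a continuous convex function with bounded sublevel sets on the CAT(0) space $\prod Z_{s_i}$. So a shortest chain exists. Its segments, placed in the successive chambers, form the required geodesic.
\end{proof}

\subsection{Root functions}
Write $d_s$ for the distance to $Z_s$. For $z\in Z$ define $\eta_z\in Q$ by $\eta_z(\alpha_s)=d_s(z)$. For $v\in V$ set
\[F_v:\U\to\R,\qquad F_v(wz)=\eta_z(w^{-1}v).\]
This is well defined, because $W_{S(z)}$ fixes $\eta_z$. We have $F_{wv}(wx)=F_v(x)$, and $F_v$ depends linearly on $v$. The function $F_v$ is continuous on each chamber, hence along polygonal geodesics.

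\begin{lem}\label{lem_root}
Let $\beta$ be a root with $F_\beta(x)>0$. Then $F_\beta$ is positive near $x$. Moreover, we can write $x=wz$ such that $w^{-1}\beta$ is positive and $(w^{-1}\beta,\alpha_t)\leq0$ for all $t\in S(z)$.
\end{lem}

\begin{proof}
Write $x=wz$ and $J=S(z)$. The root $w^{-1}\beta$ has a coefficient $c>0$ at some $s\notin J$. For all $u\in W_J$, the root $(wu)^{-1}\beta$ has the same coefficient at $s$ and is therefore positive. Thus $F_\beta(wuy)\geq c\cdot d_s(y)$, which gives the first claim.

Choose $w$ within its coset $wW_J$ such that the reflection $\rho$ in $\beta'=w^{-1}\beta$ has minimal length. Suppose $(\beta',\alpha_t)>0$ for some $t\in J$. Then the roots $\rho\alpha_t$ and $t\rho\alpha_t$ have a negative coefficient at $s$. By (W1),
\[\ell(t\rho t)<\ell(t\rho)=\ell(\rho t)<\ell(\rho).\]
But $t\rho t$ is the reflection in $(wt)^{-1}\beta$, a contradiction.
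\end{proof}

A root $\beta$ \emph{separates} a subset of $\U$ if $F_\beta$ takes both a positive and a negative value on it.

\begin{lem}\label{lem_sep}
A finite subset of $\U$ is separated by only finitely many roots. If it is separated by none, then it lies in one chamber.
\end{lem}

\begin{proof}
Let the points be $w_iz_i$. If $\beta$ separates them, then $w_i^{-1}\beta$ is positive and $w_j^{-1}\beta$ is negative for some $i,j$. By (W1), there are finitely many such $\beta$.

Suppose there are none. By (W3), the functional $\sum_iw_i\eta_{z_i}$ lies in some $wQ$. Thus, for each $s$, the numbers $F_{w\alpha_s}(w_iz_i)$ have a non-negative sum. No two of them have opposite signs, so all of them are non-negative. This means $w^{-1}w_i\eta_{z_i}\in Q$. By (W3), $w^{-1}w_i\in W_{S(z_i)}$, and so $w_iz_i=wz_i$.
\end{proof}

\section{Reduction to a distance Lemma}

We say that the \emph{angle condition} holds if $\angle(Z_s,Z_t)\geq\frac\pi{m_{st}}$ for all $s\neq t$ with $m_{st}<\infty$. In this case, the unit speed geodesic $\gamma$ from a point outside $Z_t$ to its projection in $Z_t$ satisfies
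\begin{equation}\label{eq_slope}
(d_s\circ\gamma)'(0)\leq-a_{st}\qquad\text{for all }s\in S.
\end{equation}
This is obvious if $s=t$ or $m_{st}=\infty$, and it is Lemma~\ref{lem_move} otherwise.

The following estimate will be proved in Section~\ref{sec_proof}.

\begin{lem}\label{lem_dist}
Assume the angle condition. Let $J\subset S$, $q\in Z$ and $v\in V$ satisfy $d_t(q)\leq-(v,\alpha_t)$ for all $t\in J$. Then, for all $u\in W_J$ and $z\in Z$,
\[|q,uz|^2\leq|q,z|^2+2\big(F_v(uz)-F_v(z)\big).\]
\end{lem}

We apply it to points $q$ given by the resolvent of a convex function, in the sense of Jost and Mayer \cite{Jos,May}.

\begin{prop}\label{prop_convex}
Assume the angle condition. For every root $\beta$, the function $\max\{F_\beta,0\}$ is convex along polygonal geodesics.
\end{prop}

\begin{proof}
Let $p$ be an interior point of a polygonal geodesic, and let $x^\pm$ be the two points on the geodesic at a small distance $r$ from $p$. By continuity, it is enough to verify the midpoint inequality for such triples. It is trivial if $F_\beta(p)\leq0$. So we assume $F_\beta(p)>0$ and prove
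\begin{equation}\label{eq_mid}
F_\beta(x^+)+F_\beta(x^-)\geq2F_\beta(p).
\end{equation}

By Lemma~\ref{lem_root}, after applying an element of $W$ we have $p\in Z$, the root $\beta=\sum c_s\alpha_s$ is positive, and $(\beta,\alpha_t)\leq0$ for all $t\in J=S(p)$. Since $r$ is small, $x^\pm\in W_JZ$. The restriction $h=\sum c_sd_s$ of $F_\beta$ to $Z$ is convex, continuous and non-negative. For $\epsilon>0$, let $q\in Z$ minimize
\[\epsilon h+\tfrac12|p,\cdot|^2 .\]

We claim that $d_t(q)\leq-\epsilon(\beta,\alpha_t)$ for all $t\in J$. For $q\in Z_t$ this holds by the choice of $\beta$. Otherwise move $q$ towards $Z_t$. Minimality, \eqref{eq_slope} and Lemma~\ref{lem_move} give
\[0\leq-\epsilon\sum_sc_sa_{st}+d_t(p)-d_t(q)=-\epsilon(\beta,\alpha_t)-d_t(q),\]
which proves the claim.

Hence Lemma~\ref{lem_dist} applies with $v=\epsilon\beta$. For $x=uz$ with $u\in W_J$ it gives
\[|q,x|^2\leq|q,z|^2+2\epsilon\big(F_\beta(x)-h(z)\big).\]
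On the other hand, \eqref{eq_cat}, the convexity of $h$ and the minimality of $q$ imply
\[|q,z|^2+2\epsilon h(q)+|p,q|^2\leq2\epsilon h(z)+|p,z|^2 .\]
By \eqref{eq_star}, $|p,z|=|p,x|$. Adding the two inequalities and discarding $|p,q|^2$, we get
\[|q,x|^2\leq|p,x|^2+2\epsilon\big(F_\beta(x)-h(q)\big).\]

We use this for $x^+$ and $x^-$. Since $|q,x^+|+|q,x^-|\geq2r$,
\[2r^2\leq|q,x^+|^2+|q,x^-|^2\leq2r^2+2\epsilon\big(F_\beta(x^+)+F_\beta(x^-)-2h(q)\big).\]
Thus $F_\beta(x^+)+F_\beta(x^-)\geq2h(q)$. Finally, $|p,q|^2\leq2\epsilon h(p)$, so $q\to p$ as $\epsilon\to0$. This proves \eqref{eq_mid}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Assume the angle condition. For a set $\Psi$ of roots, let
\[X_\Psi=\{x\in\U:F_\beta(x)\leq0\text{ for all }\beta\in\Psi\}.\]
This set is closed by Lemma~\ref{lem_root}. By Proposition~\ref{prop_convex}, it contains every polygonal geodesic between two of its points. So it is a complete geodesic space in the restricted metric.

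Let $n(\Psi)$ be the number of pairs of roots $\{\beta,-\beta\}$ disjoint from $\Psi$. We show by induction that $X_\Psi$ is empty or CAT($\kappa$) whenever $n(\Psi)$ is finite. If $n(\Psi)=0$, no root separates $X_\Psi$. By Lemma~\ref{lem_sep}, every finite subset of $X_\Psi$ lies in a chamber. The CAT($\kappa$) inequality involves only five points at a time, so it holds in $X_\Psi$.

Otherwise choose a pair $\{\beta,-\beta\}$ disjoint from $\Psi$, and set $X^\pm=X_{\Psi\cup\{\pm\beta\}}$. Then $X_\Psi=X^+\cup X^-$, and we may assume that both pieces are non-empty. They are CAT($\kappa$) by induction. Their intersection $X_{\Psi\cup\{\beta,-\beta\}}$ is closed and convex in each of them. A polygonal geodesic from $X^+$ to $X^-$ stays in $X_\Psi$ and therefore meets this intersection. Hence $X_\Psi$ is isometric to the gluing of $X^+$ and $X^-$ along $X^+\cap X^-$. By Reshetnyak's theorem, it is CAT($\kappa$).

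Given a finite subset of $\U$, let $\Psi$ consist of the roots $\beta$ with $F_\beta\leq0$ on it. The subset lies in $X_\Psi$, and $n(\Psi)$ is finite by Lemma~\ref{lem_sep}. As $\U$ is complete and geodesic, it follows that $\U$ is CAT($\kappa$).

\medskip

Conversely, assume that $\U$ is CAT($\kappa$), hence CAT(0). Let $s\neq t$ with $m=m_{st}<\infty$, and put $D=\langle s,t\rangle$. The finite union of chambers $DZ$ is closed, and it is convex by Lemma~\ref{lem_geo}. For $x\in Z_s$ consider the points $x_j=(ts)^jx$, $j\in\mathbb Z/m$. They satisfy
\[sx_j=x_{-j},\qquad|x_j,x_{j+1}|=|x,tx|\leq2d_t(x).\]
The function $\sum_j|x_j,\cdot|^2$ is $D$-invariant and has a unique minimum point $o$ in $DZ$. Being fixed by $D$, this point lies in $Z$, and then in $Z_s\cap Z_t$. In particular the two mirrors intersect, and $|x_j,o|=|x,o|$ for all $j$.

We estimate $|x,o|$ as in Gromov's Wirtinger inequalities \cite{Gro01}. Majorize the closed polygon $(x_j)$ by a convex plane figure. Let $\tilde x_j$ be the boundary points corresponding to $x_j$, and let $\tilde o$ be their barycenter. The minimality of $o$ and the discrete Wirtinger inequality in the plane give
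\[m|x,o|^2\leq\sum_j|\tilde x_j,\tilde o|^2\leq\frac{\sum_j|\tilde x_j,\tilde x_{j+1}|^2}{4\sin^2\frac\pi m}\leq\frac{m\,d_t(x)^2}{\sin^2\frac\pi m}.\]
By Lemma~\ref{lem_sine}, $\angle(Z_s,Z_t)\geq\frac\pi m$.
\end{proof}

\section{Proof of the distance Lemma}\label{sec_proof}

Assume the angle condition and fix $J,q,v,u,z$ as in Lemma~\ref{lem_dist}. We may assume $k=\ell(u)\geq1$.

\subsection{Folding a segment}
We fold a segment of the Tits cone of $W_J$ into the fundamental chamber. Folded segments of this kind are familiar from path models; compare \cite{KM}. Choose $\xi,\eta\in V^*$ with
\begin{equation}\label{eq_ends}
\xi(\alpha_t)>d_t(q),\qquad\eta(\alpha_t)>d_t(z)\qquad\text{for all }t\in J,
\end{equation}
and set $\sigma_\tau=(1-\tau)\xi+\tau\,u\eta$ for $\tau\in[0,1]$.

For a positive root $\beta$ of $W_J$, the affine function $\tau\mapsto\sigma_\tau(\beta)$ is positive at $0$ and non-zero at $1$. It has a zero in $[0,1]$ exactly if $u^{-1}\beta$ is negative, which happens for $k$ roots. Distinct positive roots are not proportional. So, for given $\eta$ and for $\xi$ outside finitely many hyperplanes, these zeros are distinct. We assume this and list them as
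\[0=\tau_0<\tau_1<\dots<\tau_k<\tau_{k+1}=1,\]
where $\tau_0$ and $\tau_{k+1}$ have been added.

\begin{lem}\label{lem_word}
There is a word $u=s_1\cdots s_k$ in $J$ such that, with $u_i=s_1\cdots s_i$,
\[\sigma_\tau(u_i\alpha_t)>0\qquad\text{for }0\leq i\leq k,\quad\tau\in(\tau_i,\tau_{i+1}),\quad t\in J,\]
and $\sigma_{\tau_i}$ vanishes on $\beta_i=u_{i-1}\alpha_{s_i}$ for $1\leq i\leq k$.
\end{lem}

\begin{proof}
The inequalities hold for $u_0=1$. Suppose $u_{i-1}$ has been found. Then $\sigma_{\tau_i}$ is non-negative on the roots $u_{i-1}\alpha_t$, $t\in J$. Up to sign, every root of $W_J$ is a non-negative combination of these, and $\sigma_{\tau_i}$ vanishes on exactly one pair of opposite roots of $W_J$. Hence $\sigma_{\tau_i}(u_{i-1}\alpha_t)=0$ for exactly one $t\in J$, which we call $s_i$. The identity
\begin{equation}\label{eq_reflect}
u_i\alpha_t=u_{i-1}\alpha_t-2a_{s_it}\,\beta_i
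\end{equation}
shows that all $\sigma_\tau(u_i\alpha_t)$ are positive just after $\tau_i$, hence on $(\tau_i,\tau_{i+1})$. In the last step we obtain $\eta(u^{-1}u_k\alpha_t)>0$ for all $t\in J$. So these roots $u^{-1}u_k\alpha_t$ are positive, and $u_k=u$ by (W1).
\end{proof}

Define $\mu_i>0$ by
\begin{equation}\label{eq_mu}
\sigma_\tau(\beta_i)=\tfrac12\mu_i(\tau_i-\tau).
\end{equation}
For $t\in J$ set $f_t(\tau)=\sigma_\tau(u_i\alpha_t)$ on $[\tau_i,\tau_{i+1}]$. By Lemma~\ref{lem_word} and \eqref{eq_reflect}:
\begin{itemize}
\item $f_t$ is continuous, piecewise affine and non-negative, and $f_{s_i}(\tau_i)=0$;
\item the slope of $f_t$ jumps by $\mu_ia_{s_it}$ at $\tau_i$;
\item $f_t(0)=\xi(\alpha_t)$ and $f_t(1)=\eta(\alpha_t)$.
\end{itemize}
Let $b_t$ be the affine function which agrees with $f_t$ at $0$ and $1$. Evaluating \eqref{eq_mu} at $0$ and $1$, we find
\begin{equation}\label{eq_lambda}
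\Lambda:=\sum_{i=1}^k\mu_ib_{s_i}(\tau_i)=2\sum_{i=1}^k\Big(\xi(\beta_i)\,\eta(\alpha_{s_i})-\xi(\alpha_{s_i})\,\eta(u^{-1}\beta_i)\Big).
\end{equation}

\subsection{Pulling a path towards the mirrors}
For $(z_1,\dots,z_k)\in Z^k$ put $z_0=q$, $z_{k+1}=z$ and
\[E=\frac12\sum_{i=0}^k\frac{|z_i,z_{i+1}|^2}{\tau_{i+1}-\tau_i},\qquad\Pi=\sum_{i=1}^k\mu_i\,d_{s_i}(z_i).\]
For $\lambda\in[0,1]$, the function $E+\lambda\Pi$ on $Z^k$ is continuous and convex with bounded sublevel sets. Let $M(\lambda)$ be its minimum. The following maximum principle compares minimizers with the folded segment.

\begin{lem}\label{lem_max}
If $(z_1,\dots,z_k)$ minimizes $E+\lambda\Pi$, then for all $t\in J$ and all $i$
\[d_t(z_i)\leq(1-\lambda)\,b_t(\tau_i)+\lambda f_t(\tau_i).\]
\end{lem}

\begin{proof}
Fix $t$ and set $f=(1-\lambda)b_t+\lambda f_t\geq0$. Let $g$ be affine on each $[\tau_i,\tau_{i+1}]$, with $g(\tau_i)=d_t(z_i)$. By \eqref{eq_ends}, $g-f$ is negative at $0$ and $1$.

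Suppose $g(\tau_i)>f(\tau_i)$ for some $1\leq i\leq k$. Then $z_i\notin Z_t$, and we move $z_i$ towards $Z_t$ while keeping the other points fixed. Minimality, Lemma~\ref{lem_move} and \eqref{eq_slope} yield
\[0\leq\frac{g(\tau_{i-1})-g(\tau_i)}{\tau_i-\tau_{i-1}}+\frac{g(\tau_{i+1})-g(\tau_i)}{\tau_{i+1}-\tau_i}-\lambda\mu_ia_{s_it}.\]
The right hand side is the jump of the slope of $g-f$ at $\tau_i$. Thus $g-f$ is convex on every interval on which it is positive. It would vanish at both ends of a maximal such interval, so there is none.
\end{proof}

\begin{cor}\label{cor_energy}
We have $|q,uz|^2\leq|q,z|^2+\Lambda$.
\end{cor}

\begin{proof}
Since $f_{s_i}(\tau_i)=0$, Lemma~\ref{lem_max} shows that $\Pi\leq(1-\lambda)\Lambda$ at every minimizer of $E+\lambda\Pi$. Using this minimizer as a competitor for $\lambda'\geq\lambda$, we get
\[M(\lambda')\leq M(\lambda)+(\lambda'-\lambda)(1-\lambda)\Lambda .\]
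Summing over finer and finer partitions of $[0,1]$ gives $M(1)\leq M(0)+\frac12\Lambda$. Placing the $z_i$ on the segment $qz$ shows $M(0)\leq\frac12|q,z|^2$.

A minimizer for $\lambda=1$ has $\Pi=0$, so $z_i\in Z_{s_i}$ for $1\leq i\leq k$. Together with the word $s_1\cdots s_k$, it is a chain from $q$ to $uz$. By the Cauchy--Schwarz inequality,
\[|q,uz|^2\leq\Big(\sum_i|z_i,z_{i+1}|\Big)^2\leq2E=2M(1)\leq|q,z|^2+\Lambda.\qedhere\]
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Lemma~\ref{lem_dist}]
Set $\xi_0=-(v,\cdot)$. By assumption, $(\xi_0,\eta_z)$ is the limit of a sequence of pairs $(\xi,\eta)$ as above. There are finitely many words of length $k$, so we may assume that Lemma~\ref{lem_word} provides the same word for all of them. The formula for the reflections $s_i$ gives two telescoping sums:
\begin{align*}
u^{-1}v-v&=\sum_i\big(u_i^{-1}v-u_{i-1}^{-1}v\big)=2\sum_i\xi_0(\beta_i)\,\alpha_{s_i},\\
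u^{-1}v-v&=u^{-1}\sum_i\big(u_{i-1}v-u_iv\big)=-2\sum_i\xi_0(\alpha_{s_i})\,u^{-1}\beta_i .
\end{align*}
Therefore, by \eqref{eq_lambda}, the numbers $\Lambda$ converge to
\[2\eta_z(u^{-1}v-v)=2\big(F_v(uz)-F_v(z)\big).\]
The lemma follows from Corollary~\ref{cor_energy}.
\end{proof}

\section{Cones, balls and polyhedra}

It remains to deduce the other statements of the introduction. We write $CY$ for the euclidean cone over $Y$, with tip $o$, and set $C\emptyset=\{o\}$. By Berestovskii's theorem \cite[II.3.14]{BH}, $Y$ is CAT(1) if and only if $CY$ is CAT(0).

\begin{proof}[Proof of Theorem~\ref{thm_one}]
The cones $CZ_s$ are non-empty, closed and convex in the CAT(0) space $CZ$. We claim that the natural bijection
\[\U(W,CZ)\to C\,\U(W,Z)\]
is an isometry. It is isometric on each chamber, hence $1$-Lipschitz. For the converse, consider points at distances $a,b$ from the tip. There is a chain of length $a+b$ between them which passes through $o$. Suppose that their directions are joined by a chain $(z_i)$ of length $L<\pi$. Draw rays in the plane with consecutive angles $|z_i,z_{i+1}|$, and join the points at radii $a,b$ on the outer rays by a segment. The radii at which it meets the rays define a chain in $CZ$ of length $(a^2+b^2-2ab\cos L)^{1/2}$. This proves the claim.

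By Theorem~\ref{thm_main}, we only have to express the angle condition for two cones $CA,CB$ in terms of $A,B$. Let $x\in A$ and $r>0$. If $|x,A\cap B|\geq\frac\pi2$, the projection of $(x,r)$ to $CA\cap CB=C(A\cap B)$ is the tip. Angles at the tip are distances in $Z$, truncated at $\pi$. So the condition at $o$ is \eqref{eq_far}.

If $0<|x,A\cap B|<\frac\pi2$, the projection is $\hat p=(p,r\cos|x,p|)$, where $p$ is the point of $A\cap B$ nearest to $x$. The space of directions at $\hat p$ is the spherical suspension of the space of directions of $Z$ at $p$. The direction to $(x,r)$ is the point of the equator given by $px$. The directions into $CB$ are the two poles and the meridians through the directions $py$ with $y\in B$. The distance from our point of the equator to such a meridian is $\min\{\frac\pi2,\angle_p(x,y)\}$. Hence $\angle_{\hat p}(CA,CB)=\angle_p(A,B)$, and the condition away from $o$ is \eqref{eq_angle}.
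\end{proof}

The conditions in Theorems~\ref{thm_main} and~\ref{thm_one} involve two mirrors at a time and become weaker as $m_{st}$ grows. This proves Corollary~\ref{cor_pairs}.

\begin{proof}[Proof of Corollary~\ref{cor_local}]
After rescaling, $\kappa\leq0$ or $\kappa=1$. Fix $z\in Z$ and put $J=S(z)$. Let $r<\frac\pi8$ be so small that the closed $4r$-ball around $z$ is CAT($\kappa$), meets only the mirrors with $s\in J$, and meets them in convex sets. Let $B$ be the closed $r$-ball around $z$, with mirrors $B_s=B\cap Z_s$ for $s\in J$.

A chain of length less than $3r$ which starts in $B$ stays in the $4r$-ball. The radial retraction of that ball onto $B$ preserves the mirrors and is $1$-Lipschitz by triangle comparison. Together with \eqref{eq_star}, this identifies $\U(W_J,B)$ isometrically with the closed $r$-ball around $z$ in $\U(W,Z)$. Hence $\U(W,Z)$ has curvature at most $\kappa$ if and only if $\U(W_J,B)$ is CAT($\kappa$) for every $z$ and all small $r$.

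All mirrors $B_s$ contain $z$, and \eqref{eq_far} is void for them. By Theorems~\ref{thm_main} and~\ref{thm_one}, the space $\U(W_J,B)$ is CAT($\kappa$) exactly if the $B_s$ satisfy \eqref{eq_angle}. As $\angle_z(B_s,B_t)=\angle_z(Z_s,Z_t)$, the stated condition is necessary.

For sufficiency, let $x\in B_s$ and let $p$ be its nearest point in $Z_s\cap Z_t$. Then $p\in\{x,z\}$ or $\angle_p(x,z)\geq\frac\pi2$. In either case $|p,z|\leq|x,z|$. So $p$ is also the nearest point to $x$ in $B_s\cap B_t$. Therefore $\angle_p(B_s,B_t)\geq\angle_p(Z_s,Z_t)$ at every $p\in B_s\cap B_t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_poly}]
In the spherical case we rescale and pass to the cone over $P$, as in the proof of Theorem~\ref{thm_one}. So let $P$ be euclidean or hyperbolic. It is defined by inequalities $\psi_s\geq0$, where $\psi_s$ is affine on euclidean space, respectively linear on Minkowski space, with unit gradient $e_s$. Our assumption gives $\langle e_s,e_t\rangle\leq0$ for $s\neq t$. Let $H_s$ be the hyperplane $\psi_s=0$ and let $P_s=P\cap H_s$.

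If $H_s$ and $H_t$ are disjoint, the condition of Theorem~\ref{thm_main} for this pair says $m_{st}=\infty$, as claimed. Suppose they meet. The inverse of the Gram matrix of $e_s,e_t$ has non-negative entries. So the projection of $x\in P$ to $H_s\cap H_t$ has the form $x-ae_s-be_t$ with $a,b\geq0$, up to a positive factor in the hyperbolic case. Subtracting $ae_s+be_t$ does not decrease any of the other defining functions. Hence this projection lies in $P$, and for the same reason so does the projection of $x$ to $H_t$.

Consequently, the shortest segment $xp$ from $x\in P_s\setminus P_t$ to $P_s\cap P_t$ is orthogonal to $H_s\cap H_t$. It makes an angle of at least $\theta_{st}$ with every segment $py\subset P_t$. If $\theta_{st}<\frac\pi2$, equality holds when $y$ is the projection of $x$ to $H_t$. Thus $\inf_p\angle_p(P_s,P_t)=\theta_{st}$, and Theorem~\ref{thm_main} applies.
\end{proof}

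\end{document}
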